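\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\xs}{x_\star}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\tn}[1]{\|#1\|_2}
\newcommand{\Op}{O_{\prec}}

\begin{document}

\title[Randomly Initialized Alternating Minimization]{Sample Complexity of Randomly Initialized Alternating Minimization for Real Phase Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 90C26; Secondary 65K10, 94A12, 60B20}
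\keywords{Phase retrieval, mixed linear regression, alternating minimization, random initialization, virtual-sequence decoupling}

\begin{abstract}
We study the recovery of a vector $\xs\in\R^n$ from the magnitudes of $m$ real Gaussian measurements by alternating minimization (AM), started at a random point and run on the same measurements throughout. We prove that a polylogarithmic oversampling factor is both sufficient and necessary for fast convergence. If $m\ge n\log^Cn$, then AM recovers $\pm\xs$ exactly with high probability, after $(\frac12+o(1))\log_2n$ iterations when $m$ is polynomial in $n$. If $2n\le m\le n\log^cn$, then the iterates stay asymptotically orthogonal to $\xs$ for $n^{1/2-\varepsilon}$ iterations. In particular, no constant oversampling ratio gives fast convergence. Earlier iteration bounds for randomly initialized AM require either fresh measurements in each step or more than $n^{3/2}$ measurements. Both proofs decouple the iterates from the measurements through a family of virtual sequences. The upper bound also uses an exact finite expansion of the iterates, in which ill-conditioned inverses act only on small remainders.
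\end{abstract}

\maketitle

\section{Introduction}

Real phase retrieval asks for a vector $\xs\in\R^n$, up to sign, given
\[
b=|A\xs|\in\R^m .
\]
The matrix $A\in\R^{m\times n}$ is known, its rows are $a_1^T,\dots,a_m^T$, and the absolute value acts entrywise. The same problem appears in statistics as noiseless mixed linear regression with two symmetric components. We work in the Gaussian model, where the entries of $A$ are i.i.d.\ $\mathcal N(0,1)$.

The oldest algorithm for phase retrieval is alternating minimization (AM), also called error reduction or the Gerchberg--Saxton method \cite{GS,Fienup}. It guesses the missing signs from the current estimate and then solves a least-squares problem. It has no tuning parameter, and it is commonly started at a random point. We ask how many measurements and how many iterations it needs when used in this way.

With a spectral initialization, AM is well understood. Netrapalli, Jain and Sanghavi \cite{NJS} analyzed a version that draws new measurements in each iteration. Waldspurger \cite{Wald} removed the resampling and proved linear convergence from $O(n)$ complex Gaussian measurements.

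A random initialization is harder to analyze, because its correlation with $\xs$ is only of order $n^{-1/2}$. In the complex model, Waldspurger \cite{Wald} proved convergence when $m$ is of order $n^2$ and conjectured that order $n$ suffices. Zhang \cite{Zhang} lowered the requirement to order $n^{3/2}\log^{7/2}n$. Iteration bounds at nearly linear sample size are known for resampled AM, from Zhang \cite{ZhangBatch} in the complex model and from Chandrasekher, Pananjady and Thrampoulidis \cite{CPT} in the real model. Resampling makes each iterate independent of the data used to update it, and these analyses depend on that independence.

For gradient descent on the smooth intensity loss, Chen, Chi, Fan and Ma \cite{CCFM} proved fast convergence from a random start with $O(n\log^{13}m)$ real measurements and no resampling. They left open whether other iterative methods, AM among them, behave in the same way. Table~\ref{tab} collects these results, which lead to the following question:
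\begin{center}
\emph{How many measurements does randomly initialized AM need\\ in order to converge quickly without resampling?}
\end{center}

The obstacle is that the AM update is discontinuous. The analysis of \cite{CCFM} compares the iterates with auxiliary sequences run on slightly modified data, and needs these sequences to stay very close. For AM, a small modification flips some signs, and the flips enlarge the discrepancy in the next step.

\begin{table}[t]
\centering
\caption{Randomly initialized methods for Gaussian phase retrieval. The last column counts iterations until a fixed small neighborhood of the solution is reached. Constant factors are omitted in the first four rows.}
\label{tab}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c}
\hline
Method & Field & Resampling & Sample size & Iterations\\ \hline\hline
Gradient descent \cite{CCFM} & $\R$ & no & $n\log^{13}n$ & $\log n$\\
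AM \cite{CPT,ZhangBatch} & $\R$, $\mathbb C$ & yes & $n\operatorname{polylog}n$ & $\log n$\\
AM \cite{Wald} & $\mathbb C$ & no & $n^2$ & $\log n$\\
AM \cite{Zhang} & $\mathbb C$ & no & $n^{3/2}\log^{7/2}n$ & $\log n$\\ \hline
\textbf{AM (Theorem \ref{thm:up})} & $\R$ & no & $m\ge n\log^Cn$ & $(\frac12+o(1))\log_2n$\\
\textbf{AM (Theorem \ref{thm:low})} & $\R$ & no & $2n\le m\le n\log^cn$ & more than $n^{1/2-\varepsilon}$\\ \hline
\end{tabular}
\end{table}

\subsection{Our Contribution}
We answer the question in the real model, up to the exponent of the logarithm: the required sample size is
\[
m=n\log^{\Theta(1)}n .
\]
Above $n\log^Cn$ measurements, AM terminates at $\pm\xs$, and we find the number of iterations to leading order. This settles the question of \cite{CCFM} for AM. Below $n\log^cn$ measurements, AM makes no progress for polynomially many iterations. We are not aware of an earlier lower bound of this kind for AM.

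Our approach resembles in part the analysis of the Riemannian Gauss--Newton method for matrix sensing by Wu, Cai, Xu and Yang \cite{WCXY}. They write a least-squares update as finitely many explicit terms plus an exact remainder. The explicit terms are estimated sharply with virtual sequences, which come from Gaussian rotation invariance and go back to \cite{SZ,CWX}. A lossy bound on the inverse is applied to the remainder alone.

Our upper bound has a similar division of work but different virtual sequences, since ours cannot be required to stay close to the true one. We use a family that contains the true sequence exactly and whose members have independent coordinates. The lossy bounds then concern two small matrices that describe the history of the iteration.

\subsection{Related Work}
We reveal the randomness of $A$ one iteration at a time. This conditioning method is due to Bolthausen \cite{Bolt} and Bayati and Montanari \cite{BM}. The work closest to ours is \cite{Zhang}, which applies it to AM and takes a union bound over the resulting coefficients. There, the feedback from earlier iterations is treated as an additive error that must be smaller than $n^{-1/2}$. We keep the feedback in the model and show that its effect is small \emph{relative to the current correlation}.

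Conditioning over a growing number of iterations is used for randomly initialized approximate message passing in \cite{LFW}, and \cite{CSX} studies that algorithm for phase retrieval. Our lower bound borrows the view of iterates as noisy Gaussian observations of the signal from \cite{CMW}. It also follows \cite{SER} in tracking how much of the signal lies in the span of the past queries. Bounds that hold for general algorithms allow a constant-factor gain per step, and so give only logarithmic lower bounds. We obtain a polynomial one from the fact that AM can flip only a limited number of signs in total.

Random initialization has also been analyzed for online stochastic gradient descent \cite{TV}. Benign landscapes with $O(n)$ measurements are known for smoothed \cite{CHLW} and overparametrized \cite{McRae} amplitude losses. For mixed linear regression, local convergence of resampled AM is proved in \cite{YCS}, and superlinear rates are proved in \cite{GR,CPT}.

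\subsection{Notation}
We write $\tn{\cdot}$ for the Euclidean norm and the spectral norm. On the measurement space $\R^m$ we use the normalized quantities
\[
\ip{u,v}:=\frac1mu^Tv,\qquad \nm u:=\ip{u,u}^{1/2},\qquad \nm u_4:=\Big(\frac1m\sum_iu_i^4\Big)^{1/4},
\]
and a unit vector of $\R^m$ has $\nm u=1$. The orthogonal projection onto a subspace $V$ is $P_V$, and $P_V^\perp:=I-P_V$. The product $\odot$, powers and $\sgn$ act entrywise, with $\sgn(0)=1$. For an index set $S$, $A_S$ consists of the rows in $S$, and $\R^S$ is the space of vectors supported on $S$. We set $\hat x:=x/\tn x$ and
\[
\gamma:=n/m,\qquad L:=\log m,\qquad \kappa:=2/\pi .
\]
The letters $C,c$ denote positive universal constants that may change between lines. Both $X\prec Y$ and $X=\Op(Y)$ mean that the absolute value or norm of $X$ is at most $L^CY$. An event holds \emph{with high probability} (w.h.p.) if its probability is at least $1-C/\log n$. In all lemmas and proofs, $m\ge2n$ and $n$ is sufficiently large.

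\subsection{Organization}
Section~\ref{sec:alg} describes the algorithm. Section~\ref{sec:theory} states the two theorems, explains the ideas behind them, and proves them from a sequence of lemmas. Section~\ref{sec:conc} lists what remains open. The lemmas are proved in the appendices.

\section{Algorithm}\label{sec:alg}

\subsection{Preliminaries}
By scaling, we assume $\tn\xs=1$. Let $g:=A\xs$, so that $b=|g|$. Let $E$ be the range of $A$, and put $P:=P_E$. For $x\ne0$, define
\[
u(x):=b\odot\sgn(Ax),\qquad F(x):=(A^TA)^{-1}A^Tu(x),\qquad \bar F(x):=\E\big[m^{-1}A^Tu(x)\big].
\]
These maps depend only on $\hat x$. Write $\xs^T\hat x=\sin\phi$ with $|\phi|\le\pi/2$. Differentiating the classical identity $\E|a_1^T\xs||a_1^Tx|=\kappa\tn x(\cos\phi+\phi\sin\phi)$ in $x$ gives
\begin{equation}\label{eq:pop}
\bar F(x)=\kappa\,(\phi\,\xs+\cos\phi\;\hat x).
\end{equation}
Thus $\bar F(x)$ has component $\kappa(\phi+\sin\phi\cos\phi)$ along $\xs$, and its orthogonal part has norm $\kappa\cos^2\phi$. In particular, $\bar F$ approximately doubles a small correlation.

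\subsection{AM algorithm}
AM minimizes $\tn{Ax-u}$ alternately over vectors $u$ with $|u|=b$ and over $x\in\R^n$; see Algorithm~\ref{alg}. After one QR factorization of $A$, an iteration costs $O(mn)$ operations.

\begin{algorithm}
\caption{Randomly initialized AM}\label{alg}
\begin{algorithmic}[1]
\REQUIRE Matrix $A$, magnitudes $b$
\STATE Draw $x_0$ uniformly from a sphere centered at $0$, independently of $A$
\FOR{$t=0,1,\dots$}
\STATE $u_t=b\odot\sgn(Ax_t)$
\STATE $x_{t+1}=(A^TA)^{-1}A^Tu_t$
\ENDFOR
\end{algorithmic}
\end{algorithm}

We write
\[
z_t:=Ax_t,\qquad \Delta_t:=u_t-u_{t-1},\qquad s_t:=\xs^T\hat x_t=\sin\phi_t .
\]
In the measurement space the iteration reads $z_{t+1}=Pu_t$.

\begin{remark}[Connection with mixed linear regression]
Suppose that we observe $y_i=\pm a_i^T\xs$ with unknown signs. The hard-assignment EM algorithm labels observation $i$ by $\sgn(y_ia_i^Tx_t)$ and regresses the relabeled responses on $A$. This is Algorithm~\ref{alg} with $b=|y|$, so both theorems below apply to it.
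\end{remark}

\section{Theoretical Guarantees}\label{sec:theory}

\subsection{Main Results}
In both theorems, $\xs$ is a fixed unit vector, $A$ has i.i.d.\ $\mathcal N(0,1)$ entries, and $\{x_t\}$ is generated by Algorithm~\ref{alg}.

\begin{theorem}\label{thm:up}
There is a universal constant $C$ such that, if $n\ge3$ and
\[
m\ge n\log^Cn,
\]
then, with probability at least $1-C/\log n$, the time $\tau:=\min\{t:x_t=\pm\xs\}$ is finite and
\[
\Big|\tau-\frac12\log_2n\Big|\le C\Big(\frac{\log n}{\log\log n}+\log\log m\Big).
\]
\end{theorem}
\begin{proof}
See Section~\ref{sec:pfup}.
\end{proof}

\begin{theorem}\label{thm:low}
There are universal constants $c,C>0$ with the following property. Let $\varepsilon\in(0,1/2)$, $n\ge n_0(\varepsilon)$, and
\[
2n\le m\le n\log^cn .
\]
Then, with probability at least $1-C/\log n$,
\[
|\xs^Tx_t|\le n^{-\varepsilon/3}\tn{x_t}\qquad\text{for all }t\le n^{1/2-\varepsilon}.
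\]
\end{theorem}
\begin{proof}
See Section~\ref{sec:pflow}.
\end{proof}

\emph{Nearly linear sample complexity.} The points $\pm\xs$ are fixed by $F$, so Theorem~\ref{thm:up} gives exact recovery in finite time. The leading term $\frac12\log_2n$ is the number of doublings that take $n^{-1/2}$ to a constant.

\emph{Necessity of the logarithmic factor.} Theorem~\ref{thm:low} covers every fixed ratio $m/n\ge2$, however large. The logarithmic factor in Theorem~\ref{thm:up} therefore cannot be removed by a better analysis.

\subsection{Preliminaries for the Proofs}
We may take $\tn{x_0}=\kappa$. After replacing $\xs$ by $-\xs$ if necessary, w.h.p.
\begin{equation}\label{eq:init}
\frac1{\sqrt n\log n}\le s_0\le\frac{\log n}{\sqrt n}.
\end{equation}
We condition on such an $x_0$ from now on. Let $w$ be the unit vector along $x_0-(\xs^Tx_0)\xs$, and let $\xi_0:=Aw$. Then $g$ and $\xi_0$ are independent standard Gaussian vectors.

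The first lemma bounds the error $e(x):=F(x)-\bar F(x)$ uniformly. Define $D(x,x'):=\E\nm{u(x)-u(x')}^2$.

\begin{lemma}\label{lem:unif}
W.h.p., $\xs^Te(x_0)\prec m^{-1/2}+\gamma$, and all unit vectors $x,x'$ satisfy $e(x)\prec\sqrt\gamma$ and
\[
\tn{e(x)-e(x')}+\big|\nm{u(x)-u(x')}^2-D(x,x')\big|\prec\sqrt{\gamma\tn{x-x'}}+\gamma .
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:unif}.
\end{proof}

The second lemma describes the new randomness in each iteration. It is a real version of the conditioning argument in \cite{Zhang}. Define
\[
H_t:=\spn(g,z_0,\dots,z_t,u_0,\dots,u_{t-1}).
\]
This space is invariant under $P$, and $H_0=\spn(g,\xi_0)\subset E$. Call step $t$ \emph{fresh} if $u_t\notin H_t$. In that case, let $q_t$ be the unit vector along $P_{H_t}^\perp u_t$. Put $K:=\{0\}\cup\{t+1:\text{step $t$ is fresh}\}$.

\begin{lemma}\label{lem:cond}
Let $1\le T\le\sqrt n$. On an extended probability space, there are standard Gaussian vectors $\xi_1,\dots,\xi_T\in\R^m$ such that $\xi_{t+1},\dots,\xi_T$ are independent of one another and of $(g,\xi_k,z_k,u_k)_{k\le t}$ for each $t$, and
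\begin{equation}\label{eq:Ht}
H_t=\spn\big(g;\ \xi_k,\ k\in K,\ k\le t;\ u_0,\dots,u_{t-1}\big),\qquad t\le T .
\end{equation}
For each fresh step $t<T$, there are $\beta_t\in(0,1)$ and a unit vector $\omega_{t+1}$ along $P^\perp_{H_t+\spn(q_t)}\xi_{t+1}$ such that $H_{t+1}=H_t\oplus\spn(q_t,\omega_{t+1})$. On $\spn(q_t,\omega_{t+1})$, the operator $P$ is the projection onto
\[
p_{t+1}:=\sqrt{\beta_t}\,q_t+\sqrt{1-\beta_t}\,\omega_{t+1}.
\]
W.h.p., all these steps satisfy $\gamma/2\le\beta_t\le2\gamma$ and $\nm{\omega_{t+1}-\xi_{t+1}}\le C\sqrt{(T+L)/m}$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:cond}.
\end{proof}

We write $\Xi:=[\xi_0,\dots,\xi_T]$. The standard Gaussian estimates in Lemma~\ref{lem:std} are used throughout.

\subsection{Main Idea of the Proofs}
By \eqref{eq:pop} and Lemma~\ref{lem:unif}, the correlation doubles once it exceeds a suitable power of $\gamma$. When $m$ is nearly linear in $n$, that level is only inverse polylogarithmic, whereas $s_0\approx n^{-1/2}$. There are three challenges:
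\begin{enumerate}[label=(\roman*)]
\item computing averages along the trajectory to accuracy $m^{-1/2}$, although the update is discontinuous;
\item showing that the reuse of data does not disturb the doubling when $m\ge n\log^Cn$;
\item showing that the reuse of data stops the growth when $m\le n\log^cn$.
\end{enumerate}

\subsubsection{Virtual-sequence decoupling for Challenge (i)}
By \eqref{eq:Ht}, every iterate has an exact expansion
\begin{equation}\label{eq:exp}
z_t=f_tg+\sum_{k\le t}c_{tk}\xi_k+\sum_{k<t}\theta_{tk}u_k .
\end{equation}
The $m$ coordinates interact only through the scalar coefficients. If we freeze those coefficients, the coordinates become independent copies of one scalar process.

\begin{definition}[Virtual sequence]
Let $(G,X)\in\R\times\R^{T+1}$ be standard Gaussian. Given deterministic affine functions $\ell_t$ and numbers $\theta_{tk}$, the associated virtual sequence is
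\[
\sigma_t:=\sgn\Big(\ell_t(G,X)+|G|\sum_{k<t}\theta_{tk}\sigma_k\Big),\qquad 0\le t\le T+1 .
\]
\end{definition}

Let $\E_m$ denote the average of a function of $(G,X)$ over the $m$ rows of $[g,\Xi]$. If we choose the coefficients in \eqref{eq:exp}, then $|G|\sigma_t$ evaluated at row $i$ is exactly the $i$th entry of $u_t$. The next bound holds for all coefficients at once, so this data-dependent choice is allowed.

\begin{lemma}\label{lem:virt}
Let $1\le T\le\sqrt n$. W.h.p., for all virtual sequences, all $t\le T+1$ and $j\in\{0,1,2\}$,
\[
\big\|(\E_m-\E)\big[|G|^j\sigma_t\cdot(G,X)\big]\big\|_2\le\eta_0:=TL^3/\sqrt m .
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:virt}.
\end{proof}

\subsubsection{Exact finite expansion for Challenge (ii)}
Here we assume $m\ge n\log^{C_0}n$ for a large constant $C_0$, and we set $T:=\lceil\log n\rceil$. Then $\gamma\le L^{-C_0/2}$. Hence each of the finitely many errors $\Op(\gamma^a)$ below, with $a>0$ fixed, is at most $L^{-2}$.

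By \eqref{eq:pop} and Lemma~\ref{lem:unif}, $x_{t+1}-\kappa\hat x_t\prec\sqrt\gamma+|s_t|$. Normalizing and summing over $t$ gives
\begin{equation}\label{eq:drift}
\tn{\hat x_t-\hat x_0}+\tn{x_t-x_0}\prec\sqrt\gamma+\max_{k<t}|s_k|,\qquad 1\le t\le T .
\end{equation}
The difficult part of the trajectory ends at
\[
t_1:=\min\big(\{t:|s_t|\ge\gamma^{7/10}\}\cup\{T\}\big).
\]
If $t_1\ge1$, then \eqref{eq:init} forces $\gamma\ge1/n$, that is,
\begin{equation}\label{eq:range}
m^{-1/2}\le\gamma .
\end{equation}
Set $c_{tk}:=0$ for $k>t$. Let $c_t:=(c_{tk})_k$ and $\Gamma_t:=(c_{jk})_{0\le j,k\le t}$.

\begin{lemma}\label{lem:coef}
W.h.p., for all $t<t_1$, the coefficients in \eqref{eq:exp} are unique and satisfy
\[
|f_t|+\big|\tn{c_t}-\kappa\big|\prec\sqrt\gamma,\qquad \sum_{k<t}|\theta_{tk}|\prec\gamma,\qquad \tn{\Gamma_t^{-1}}\prec\gamma^{-3/4}.
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:coef}.
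\end{proof}

We now split $\sigma_t$ into the explicit term $\sgn\ell_t$ and the remainder $\sigma_t-\sgn\ell_t$. The explicit term is evaluated by \eqref{eq:pop}. For the remainder, we regard the signal as a shift of the Gaussian vector $X$, which costs a factor $\tn{\Gamma_t^{-1}}\prec\gamma^{-3/4}$. We can afford this because the remainder is nonzero only with probability $\Op(\gamma)$.

\begin{lemma}\label{lem:resp}
Consider a virtual sequence with $\ell_j=f_jG+c_j^TX$ whose coefficients obey the bounds of Lemma~\ref{lem:coef} up to time $t$. Then
\[
\E\big[G|G|\sigma_t\big]=2f_t+\Op\big(\gamma^{1/8}\max_{j\le t}|f_j|\big).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:pop} with $\tan\phi=f_t/\tn{c_t}$, we have $\E[G|G|\sgn\ell_t]=2f_t(1+\Op(\sqrt\gamma))$.

For the remainder, condition on $G$. Let $f:=(f_j)_{j\le t}$, $X':=(X_j)_{j\le t}$ and $\vartheta:=\sum_k|\theta_{tk}|$. We can write $\sigma_t-\sgn\ell_t=R(\Gamma_tX'+Gf)$, where $R:\R^{t+1}\to\R$ depends only on $|G|$ and the $\theta_{jk}$. The function $R$ is odd outside a Lebesgue null set, so $\E R(\Gamma_tX')=0$. Also $|R(y)|\le2\cdot\mathbf 1\{|y_t|\le|G|\vartheta\}$. Under any shift of $\Gamma_tX'$, this event has probability at most $2|G|\vartheta$, because $\tn{c_t}\ge1/2$. Differentiating the Gaussian density and applying H\"older's inequality, we obtain
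\[
\Big|\frac{d}{d\lambda}\E_{X}R(\Gamma_tX'+\lambda Gf)\Big|
=\Big|\E_{X}\big[R(\Gamma_tX'+\lambda Gf)\,G\,(\Gamma_t^{-1}f)^TX'\big]\Big|
\le C(|G|\vartheta)^{7/8}|G|\,\tn{\Gamma_t^{-1}f}.
\]
Integrate over $\lambda\in[0,1]$, multiply by $G^2$, and average over $G$. The result is $\Op(\gamma^{7/8-3/4}\tn f)$.
\end{proof}

\subsubsection{Counting sign flips for Challenge (iii)}
The algorithm sees $g$ only through $b$ and its own iterates. We will rewrite the iterates in terms of vectors $y_k=\xi_k+\mu_kg$, which are weak noisy observations of $g$. The next lemma says that, against any vector the algorithm has produced, $g$ can be replaced by a linearization of its conditional mean. Put $\eta:=L\sqrt{\eta_0}$.

\begin{lemma}\label{lem:post}
Let $1\le T\le\sqrt n$ and $\eta\le1$. W.h.p., the following holds for all $t\le T$ and $\mu\in\R^{T+1}$ with $\tn\mu\le1/2$. Put $y_k:=\xi_k+\mu_kg$, and suppose that $z_j\in\spn(y_0,\dots,y_T,u_0,\dots,u_{j-1})$ for all $j\le t$. Then
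\[
|\ip{g-b^2\odot\Xi\mu,v}|\le C\big(\eta+L\tn\mu^{3/2}\big)\nm v\qquad\text{for all }v\in\spn(y_0,\dots,y_T,u_0,\dots,u_t).
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:post}.
\end{proof}

It will follow that one iteration amplifies the signal by at most $C\gamma^{-1/2}$. The main point is that the same bound holds for a whole block of iterations, provided that few coordinates change sign within the block. The number of blocks is controlled by the next lemma.

\begin{lemma}\label{lem:flip}
W.h.p., $\tn{x_t}\ge1/4$ for all $t$, and $\sum_{t\ge1}\nm{\Delta_t}^2\le\gamma^{-C}$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:flip}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:up}}\label{sec:pfup}
The proof has three stages. The correlation first grows to $\gamma^{7/10}$, then to a constant close to one, and then the iteration terminates. The last stage uses the following local result.

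\begin{lemma}\label{lem:loc}
There is a universal $\delta_0>0$ such that, if $\gamma\le\delta_0$, then w.h.p.\ the iteration started at any $x$ with $\tn{x-\xs}\le\delta_0$ reaches $\xs$ within $C(\log L+L/\log(1/\gamma))$ steps.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:loc}.
\end{proof}

We work on the intersection of the events above, with $T=\lceil\log n\rceil$. By \eqref{eq:init}, $m^{-1/2}\prec\sqrt\gamma\,s_0$.

\textbf{Stage 1: $t\le t_1$.} We claim that $t_1<T$ and
\begin{equation}\label{eq:st1}
s_{t_1}=2^{t_1}s_0\big(1+\Op(\gamma^{1/8})\big).
\end{equation}
We may assume $t_1\ge1$. Let $\alpha_t:=\ip{g,z_t}$. Then $\alpha_0=\kappa s_0+\Op(m^{-1/2})$, and $\alpha_{t+1}=\ip{g,u_t}$ because $Pg=g$. For $t<t_1$, pairing \eqref{eq:exp} with $g$ and using Lemma~\ref{lem:coef} gives
\[
f_t=\alpha_t+\Op\big(\gamma\max_{j\le t}|\alpha_j|+m^{-1/2}\big).
\]
Moreover, $\alpha_{t+1}=\E_m[G|G|\sigma_t]$ for the virtual sequence with the coefficients in \eqref{eq:exp}. Lemmas~\ref{lem:virt} and~\ref{lem:resp}, together with $m^{-1/2}\prec\sqrt\gamma\,\alpha_0$, therefore yield
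\[
\alpha_{t+1}=2\alpha_t+\Op\big(\gamma^{1/8}\max_{j\le t}|\alpha_j|\big).
\]
By induction, $\alpha_t$ is increasing and $\alpha_t=2^t\kappa s_0(1+\Op(\gamma^{1/8}))$ for $t\le t_1$. Since $|\alpha_t|\le2$ and $2^Ts_0\to\infty$, we have $t_1<T$, and hence $|s_{t_1}|\ge\gamma^{7/10}$. With $Q:=A^TA/m$, the bounds \eqref{eq:drift} and \eqref{eq:range} give $\tn{x_{t_1}}=\kappa+\Op(\sqrt\gamma)$ and
\[
\alpha_{t_1}-\xs^Tx_{t_1}=(\alpha_0-\kappa s_0)+\xs^T(Q-I)(x_{t_1}-x_0)\prec\gamma .
\]
This proves \eqref{eq:st1}. Note also that $s_{t_1}\le1/2$, by \eqref{eq:init} and \eqref{eq:drift}.

\textbf{Stage 2: $t_1\le t\le t_2$.} Choose a constant $c_1\in(0,1/2)$ such that $\tn{\bar F(x)-\xs}\le\delta_0/2$ whenever $\phi>0$ and $\cos\phi<c_1$. Let $t_2$ be the first time with $\cos\phi_t<c_1$.

Suppose that $t_1\le t<\min(t_2,T)$ and $s_t=\max_{k\le t}|s_k|$. The latter is true at $t=t_1$. Then $s_t\ge\max(s_0,\gamma^{7/10})$, so Lemma~\ref{lem:unif} and \eqref{eq:drift} give
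\[
\xs^Te(x_t)\prec m^{-1/2}+\gamma^{3/4}+\sqrt{\gamma s_t}\prec\gamma^{1/20}s_t .
\]
Combining this with $e(x_t)\prec\sqrt\gamma$ and \eqref{eq:pop}, we get
\[
\tan\phi_{t+1}=\tan\phi_t\Big(1+\frac{\phi_t}{\sin\phi_t\cos\phi_t}\Big)\big(1+\Op(\gamma^{1/20})\big).
\]
The middle factor lies in $[2,2+\tan^2\phi_t]$. In particular $s_{t+1}>s_t$, so the argument can be repeated. Before time $t_2$, the numbers $\tan\phi_t$ grow geometrically and are at most $1/c_1$, so their squares have a bounded sum. By \eqref{eq:st1},
\[
c\,2^ts_0\le\tan\phi_t\le C\,2^ts_0,\qquad t_1\le t\le\min(t_2,T).
\]
It follows that $t_2\le T$ and, by \eqref{eq:init}, $t_2=\frac12\log_2n+O(\log\log n)$.

\textbf{Stage 3: $t>t_2$.} We have $\tau\ge t_2$ and $\tn{x_{t_2+1}-\xs}\le\delta_0$. Since
\[
\frac{L}{\log(1/\gamma)}=1+\frac{\log n}{\log(1/\gamma)}\le\frac{C\log n}{\log\log n},
\]
Lemma~\ref{lem:loc} finishes the proof. \qed

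\subsection{Proof of Theorem \ref{thm:low}}\label{sec:pflow}
Let $T:=\lfloor n^{1/2-\varepsilon}\rfloor$, so that $\eta=n^{-\varepsilon/2+o(1)}$. Let $\delta:=c_0\sqrt\gamma$, where the small universal constant $c_0$ is fixed in Step~3. Define
\[
M_t:=\spn(z_0,\dots,z_t,u_0,\dots,u_{t-1}),\qquad W_t:=M_t+\spn(u_t),\qquad \nu_t:=\nm{P_{M_t}g}.
\]
The space $M_t$ is invariant under $P$, and $H_t=M_t+\spn(g)$. The sequence $\nu_t$ is nondecreasing, and $\nu_0\le\eta$ by \eqref{eq:init}.

Let $\tilde q_t$ be the unit vector along $P_{M_t}^\perp u_t$, or zero if $u_t\in M_t$. The nonzero $\tilde q_t$ are orthonormal. By the independence in Lemma~\ref{lem:cond}, w.h.p.
\begin{equation}\label{eq:fresh}
|\ip{\tilde q_j,\xi_k}|\le C\sqrt{L/m},\qquad j<k\le T .
\end{equation}
We work on this event and on those of Lemmas~\ref{lem:cond}, \ref{lem:post}, \ref{lem:flip}, \ref{lem:std} and~\ref{lem:sparse}.

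\textbf{Step 1: dividing time into blocks.} Let $r_0:=0$. Let $r_{i+1}$ be the first $t>r_i$ for which the supports of $\Delta_{r_i+1},\dots,\Delta_t$ cover more than $\delta^6m$ coordinates, or $\infty$ if there is none. By Lemma~\ref{lem:std}(c), at least half of these coordinates have $b$-value at least $c\delta^6$. Each finite block therefore contributes at least $c\delta^{18}$ to the sum in Lemma~\ref{lem:flip}. So the number of blocks $[r_i,r_{i+1})$ is at most $J:=\gamma^{-C}$.

\textbf{Step 2: the iterates as noisy observations.} We prove by induction on $t\le T$ that $\nu_t\le n^{-\varepsilon/3}$, and that there are numbers $\mu_k$ for which $y_k:=\xi_k+\mu_kg$ satisfy
\begin{equation}\label{eq:Mt}
M_j=\spn\big(y_k,\ k\in K,\ k\le j;\ u_0,\dots,u_{j-1}\big),\qquad j\le t .
\end{equation}
This holds for $t=0$, since $z_0$ is a combination of $g$ and $\xi_0$ with a nonzero coefficient on $\xi_0$. Assume it for some $t<T$.

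For $j\le t$, let $\mu^{(j)}\in\R^{T+1}$ have entries $\mu_k$ for $k\in K$, $k\le j$, and zeros elsewhere. Put $a:=\tn{\mu^{(j)}}$. The vector $Y:=\Xi\mu^{(j)}+a^2g$ lies in $M_j$. By Lemma~\ref{lem:std}(d),
\[
a^2/2-\eta a\le\ip{g,Y}\le\nu_j\nm Y\le2\nu_j(a+a^2).
\]
Hence
\begin{equation}\label{eq:mu}
\tn{\mu^{(j)}}\le8(\nu_j+\eta).
\end{equation}
This is polynomially small in $n$, while $\delta$ is only polylogarithmically small. Lemma~\ref{lem:post} thus gives
\begin{equation}\label{eq:key}
|\ip{g-b^2\odot\Xi\mu^{(t)},v}|\le C(\eta+\delta\nu_t)\nm v,\qquad v\in W_t .
\end{equation}
For every $\mu$, we also have
\begin{equation}\label{eq:b2}
\nm{b^2\odot\Xi\mu}\le\nm{b^2}_4\nm{\Xi\mu}_4\le C\tn\mu .
\end{equation}
The last three bounds show that $\nm{P_{W_t}g}=o(1)$, so $g\notin W_t$.

If step $t$ is not fresh, then $u_t\in M_t+\spn(g)$, and $g\notin W_t$ forces $u_t\in M_t$. In this case $M_{t+1}=M_t$ and $\tilde q_t=0$. If step $t$ is fresh, then Lemma~\ref{lem:cond} shows that $z_{t+1}$ is a nonzero multiple of $\xi_{t+1}$ plus an element of $W_t+\spn(g)$. We choose $\mu_{t+1}$ to absorb the multiple of $g$. In both cases \eqref{eq:Mt} extends to $t+1$.

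\textbf{Step 3: growth within a block.} Let $j\le t$ be a fresh step. The space $H_j\cap M_j^\perp$ is spanned by $P^\perp_{M_j}g$, which lies in $E$. The vector $\tilde q_j$ is a combination of this vector and $q_j$, and $Pq_j\perp H_j$. Hence $\nm{P\tilde q_j}^2\ge\beta_j\ge\gamma/2$. We also have the orthogonal decomposition
\[
M_{j+1}=M_j\oplus\spn(P\tilde q_j)\oplus\spn((I-P)\tilde q_j).
\]
Since $g\in E$, it follows that $\nu_{j+1}^2-\nu_j^2=\ip{g,\tilde q_j}^2/\nm{P\tilde q_j}^2$. Steps that are not fresh leave $\nu_j$ unchanged. Let $r$ be the start of the block containing $t$, and let $\mathcal Q:=\spn(\tilde q_r,\dots,\tilde q_t)$. Summing over $j$ gives
\begin{equation}\label{eq:inc}
\nu_{t+1}\le\nu_r+\sqrt{2/\gamma}\;\nm{P_{\mathcal Q}g}.
\end{equation}

By \eqref{eq:Mt}, $\mathcal Q\subset W_t=\mathcal U+\mathcal Y$, where
\[
\mathcal U:=W_r+\spn(\Delta_{r+1},\dots,\Delta_t),\qquad \mathcal Y:=\spn(y_k,\ k\in K,\ r<k\le t).
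\]
By Step 1, $\mathcal U\subset W_r+\R^S$ for a set $S$ with $|S|\le\delta^6m$. The $y_k$ have Gram matrix $I+o(1)$ in spectral norm, and $\tn{\mu^{(t)}}\le\delta$. Lemma~\ref{lem:sparse} therefore gives $\nm{P_{\mathcal Y}v}\le C\delta\nm v$ for $v\in\mathcal U$.

The same bound holds for $v\in\mathcal Q$. Indeed, $\ip{\tilde q_j,y_k}$ vanishes for $k\le j$, and it equals $\ip{\tilde q_j,\xi_k}+\mu_k\ip{\tilde q_j,g}$ for $k>j$. By \eqref{eq:fresh} and Bessel's inequality, the matrix of these inner products has Frobenius norm at most $CT\sqrt{L/m}+2\tn{\mu^{(t)}}\le C\delta$.

Now write a unit vector $v\in\mathcal Q$ as $v_1+v_2$ with $v_1\in\mathcal U$ and $v_2\in\mathcal Y$. Then
\[
\nm{v_2}=\nm{P_{\mathcal Y}(v-v_1)}\le C\delta(2+\nm{v_2}).
\]
For small $c_0$, this gives $\nm{v_2}\le C\delta$ and $\nm{v_1}\le2$. Since $\mathcal Y\subset M_t$, we have $|\ip{g,v_2}|\le C\delta\nu_t$. By \eqref{eq:key},
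\[
|\ip{g,v_1}|\le|\ip{b^2\odot\Xi\mu^{(r)},v_1}|+|\ip{b^2\odot\Xi(\mu^{(t)}-\mu^{(r)}),v_1}|+C(\eta+\delta\nu_t).
\]
The first term is at most $C(\nu_r+\eta)$ by \eqref{eq:b2} and \eqref{eq:mu}. The second is at most $C\delta(\nu_t+\eta)$ by Lemma~\ref{lem:sparse} and \eqref{eq:mu}. Thus
\[
\nm{P_{\mathcal Q}g}\le C(\nu_r+\eta+\delta\nu_t),
\]
where $C$ does not depend on $c_0$. Insert this into \eqref{eq:inc}, and fix $c_0$ so small that the coefficient of $\nu_t$ is at most $1/2$. Since $\nu_t\le\nu_{t+1}$, we obtain
\[
\nu_{t+1}+\eta\le C\gamma^{-1/2}(\nu_r+\eta).
\]
The same inequality holds at the end of each earlier block. Consequently,
\begin{equation}\label{eq:final}
\nu_{t+1}\le2(C\gamma^{-1/2})^J\eta\le\exp(\gamma^{-C_1})\,\eta
\end{equation}
for a universal $C_1\ge1$. Take $c:=1/(2C_1)$ in the theorem. Then the right side is at most $e^{\sqrt{\log n}}\eta=n^{-\varepsilon/2+o(1)}$, which closes the induction.

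\textbf{Step 4: returning to the signal space.} Let $g^\sharp:=mA(A^TA)^{-1}\xs\in E$. Then $\xs^Tx_t=\ip{g^\sharp,z_t}$ and $\nm{g^\sharp}\le4$. The identities $\ip{g^\sharp,g}=1$ and $\ip{g^\sharp,\xi_0}=0$ give $\nm{P_{H_0}g^\sharp-g}\le\eta$.

Conditionally on $(g,\xi_0,E)$, all $z_t$ are fixed, while the law of $A$ is invariant under rotations of $E\cap H_0^\perp$. So $P_{H_0}^\perp g^\sharp$ has a uniformly distributed direction in this $(n-2)$-dimensional space. W.h.p., its inner product with each of $z_0,\dots,z_T$ is at most $C\sqrt{L/n}\le\eta$ in absolute value. As $\nm{z_t}\le2$, we get $|\xs^Tx_t|\le C(\nu_t+\eta)$. The theorem follows from \eqref{eq:final} and $\tn{x_t}\ge1/4$. \qed

\section{Conclusion}\label{sec:conc}
Randomly initialized AM for real Gaussian phase retrieval converges in logarithmically many iterations when the oversampling ratio exceeds a large power of $\log n$. It needs at least polynomially many iterations when the ratio is below a small power of $\log n$. Both facts come from one family of virtual sequences that contains the true trajectory.

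Two questions remain. We have not optimized the exponents $c$ and $C$, and we do not know the critical one. Also, Theorem~\ref{thm:low} is a lower bound on the running time. It does not exclude convergence after $n^{1/2-o(1)}$ or more iterations, where Lemma~\ref{lem:virt} gives no information. Our results are restricted to the real model, and they do not decide the conjecture of \cite{Wald}, which concerns complex measurements and sets no time limit.

\appendix

\section{Preliminary Lemmas}

\begin{lemma}\label{lem:std}
Let $1\le T\le\sqrt n$. The following hold w.h.p.
\begin{enumerate}[label=(\alph*)]
\item The singular values of $A/\sqrt m$ lie in $[1/4,2]$, and $\tn{A^TA/m-I}\le C\sqrt\gamma$.
\item $\tn{A_S}^2\le C(n+|S|\log(em/|S|))$ for all nonempty $S$.
\item $\#\{i:b_i\le r\}\le C(mr+L)$ for all $r>0$. Also $\min_ib_i\ge m^{-2}$ and $m^{-1}\sum_ib_i^{16}\le C$.
\item All entries of $[g,\Xi]$ are at most $C\sqrt L$ in absolute value. The Gram matrix of its columns under $\ip{\cdot,\cdot}$ is within $C\sqrt{(T+L)/m}$ of $I$ in spectral norm.
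\item $\nm{\Xi\lambda}_4\le C\tn\lambda$ for all $\lambda\in\R^{T+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
These are standard; see \cite{Ver}. The singular values of a $k\times l$ standard Gaussian matrix lie in $[\sqrt k-\sqrt l-x,\sqrt k+\sqrt l+x]$ with probability at least $1-2e^{-x^2/2}$. With union bounds and the Gaussian tail, this gives (a), (b) and (d). Part (c) follows from Chernoff's bound at dyadic values of $r$, a union bound, and Chebyshev's inequality. By Chevet's inequality, the expected $\ell_2\to\ell_4$ norm of $\Xi$ is at most $C(m^{1/4}+\sqrt T)$, and Gaussian concentration gives (e).
\end{proof}

\section{Technical Lemmas}

\begin{lemma}\label{lem:sparse}
Let $1\le T\le\sqrt n$ and $\delta\in(0,1)$ with $\delta^6m\ge T+L$. Put $W_r:=\spn(z_0,\dots,z_r,u_0,\dots,u_r)$. W.h.p.,
\[
|\ip{\Xi\lambda,v}|+|\ip{b^2\odot\Xi\lambda,v}|\le C\delta\tn\lambda\nm v
\]
for all $r<T$, all $S$ with $|S|\le\delta^6m$, all $v\in W_r+\R^S$, and all $\lambda$ supported on $\{r+1,\dots,T\}$.
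\end{lemma}
\begin{proof}
Let $B$ be the identity or the diagonal matrix with entries $\min(b_i^2,1/\delta)$. For fixed $(r,S)$, the matrix $P_{W_r+\R^S}B$ has rank at most $C\delta^6m$ and norm at most $1/\delta$. It is independent of $\xi_{r+1},\dots,\xi_T$. There are at most $\exp(C\delta^4m)$ pairs $(r,S)$. The Gaussian norm bound with $x=C'\delta^2\sqrt m$ and a union bound give
\[
\tn{P_{W_r+\R^S}B\,[\xi_{r+1},\dots,\xi_T]}\le C\delta\sqrt m
\]
for all pairs. Finally, $0\le b^2-\min(b^2,1/\delta)\le\delta b^4$, and $\nm{b^4\odot\Xi\lambda}\le\nm{b^4}_4\nm{\Xi\lambda}_4\le C\tn\lambda$.
\end{proof}

The next lemma says that, before time $t_1$, the iterates move almost along a straight line. Successive steps therefore flip nearly disjoint sets of signs, which makes the $u_t$ quantitatively independent.

\begin{lemma}\label{lem:gram}
In the setting of Lemma~\ref{lem:coef}, suppose that $t_1\ge1$. W.h.p.,
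\begin{equation}\label{eq:line}
P_{H_0}^\perp z_t=t\,P_{H_0}^\perp z_1+\Op(\gamma^{3/4}),\qquad t\le t_1,
\end{equation}
and all $f\in\R$, $\lambda\in\R^{T+1}$ and $\theta\in\R^{t_1}$ satisfy
\begin{equation}\label{eq:gram}
\Big\|fg+\Xi\lambda+\sum_{k<t_1}\theta_ku_k\Big\|\ge c\gamma^{1/4}\tn{(f,\lambda,\theta)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi$ be the projection of $\R^n$ onto $\{\xs,w\}^\perp$. By \eqref{eq:pop}, $\Pi x_1=\Pi e(x_0)$ and
\[
\Pi x_{t+1}=\frac{\kappa\cos\phi_t}{\tn{x_t}}\,\Pi x_t+\Pi e(x_t).
\]
Let $t<t_1$. By \eqref{eq:drift}, the scalar factor is $1+\Op(\sqrt\gamma)$ and $\Pi x_t\prec\sqrt\gamma$. By Lemma~\ref{lem:unif}, $e(x_t)-e(x_0)\prec\gamma^{3/4}$. Hence
\begin{equation}\label{eq:linex}
\Pi x_t=t\,\Pi x_1+\Op(\gamma^{3/4}),\qquad t\le t_1 .
\end{equation}
Applying $P_{H_0}^\perp A$ gives \eqref{eq:line}.

By \eqref{eq:pop}, Bernstein's inequality and independence, $\ip{\xi_0,u_0}=\kappa+\Op(\sqrt\gamma)$, while $\ip{g,u_0}$ and $\ip{\xi_k,u_0}$, $k\ge1$, are $\Op(\sqrt\gamma)$. As $\nm{u_0}=\nm g$ and $1-\kappa>1/3$, the Gram matrix of $g,\xi_0,\dots,\xi_T,u_0$ is at least $I/3$. Lemma~\ref{lem:cond} then gives
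\[
2\tn{\Pi x_1}\ge\nm{P_{H_0}^\perp z_1}=\sqrt{\beta_0}\,\nm{P_{H_0}^\perp u_0}\ge c\sqrt\gamma .
\]
So $\psi:=\tn{\Pi x_1}/\kappa$ satisfies $c\sqrt\gamma\le\psi\prec\sqrt\gamma$.

Let $w':=\Pi x_1/\tn{\Pi x_1}$ and $\tilde x_t:=\cos(t\psi)w+\sin(t\psi)w'$. By \eqref{eq:drift}, \eqref{eq:linex} and the definition of $t_1$, we have $\hat x_t-\tilde x_t\prec\gamma^{7/10}$ for $t<t_1$. For unit vectors $x,x'$, polar coordinates in their plane give $D(x,x')\le\frac8\pi\angle(x,x')$. If both are orthogonal to $\xs$, then $D(x,x')=\frac4\pi\angle(x,x')$. Lemma~\ref{lem:unif} now yields
\[
\nm{u_t-u(\tilde x_t)}\prec\gamma^{7/20},\qquad \nm{u(\tilde x_t)-u(\tilde x_{t-1})}^2=\frac4\pi\psi+\Op(\gamma^{3/4}).
\]
The points $\tilde x_t$ lie in order on an arc of length less than $\pi$, along which each linear functional changes sign at most once. So the vectors $u(\tilde x_t)-u(\tilde x_{t-1})$ have disjoint supports. It follows that the vectors $\psi^{-1/2}\Delta_t$, $1\le t<t_1$, have Gram matrix $\frac4\pi I+\Op(\gamma^{1/10})$.

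Each entry of $\Delta_t$ is $0$ or $\pm2b_i$, so $|\Delta_{t,i}|\le2r\mathbf 1\{b_i\le r\}+\Delta_{t,i}^2/r$. With $r=\gamma^{1/6}$, Lemma~\ref{lem:std}(c) gives $m^{-1}\sum_i|\Delta_{t,i}|\prec\gamma^{1/3}$. By Lemma~\ref{lem:std}(d), the inner products of $\psi^{-1/2}\Delta_t$ with $g$, $\xi_k$ and $u_0$ are $\Op(\gamma^{1/12})$. The whole family $g,\xi_k,u_0,\psi^{-1/2}\Delta_t$ thus has Gram matrix at least $I/4$. Finally,
\[
\sum_k\theta_ku_k=\theta'_0u_0+\sum_{t\ge1}\theta'_t\Delta_t,\qquad \theta'_t:=\sum_{k\ge t}\theta_k,
\]
and $\tn\theta\le2\tn{\theta'}$. This proves \eqref{eq:gram}.
\end{proof}

\section{Proof of Lemma \ref{lem:unif}}\label{app:unif}
Let $e_0(x):=m^{-1}A^Tu(x)-\bar F(x)$, and fix unit vectors $v,x,x'$. Both $v^T(e_0(x)-e_0(x'))$ and $\nm{u(x)-u(x')}^2-D(x,x')$ are centered averages of i.i.d.\ variables $Z$. In each case, $|Z|$ is bounded by a subexponential variable, and $Z$ vanishes unless $\sgn a_i^Tx\ne\sgn a_i^Tx'$. That event has probability at most $d:=\tn{x-x'}$. Splitting at $|Z|=CL$ gives
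\[
\E|Z|^k\le k!\,(CL)^k(d+1/m),\qquad k\ge2 .
\]
By Bernstein's inequality, both averages are $\Op(\sqrt{\gamma d}+\gamma)$ outside an event of probability $e^{-C'nL}$, for any fixed $C'$. In the same way, $v^Te_0(x)\prec\sqrt\gamma$. We take a union bound over $v$ in a $1/2$-net and $x,x'$ in an $m^{-3}$-net of the sphere.

For a net point $x$, the probability that at least $k$ rows satisfy $|a_i^Tx|\le m^{-2}$ is at most $m^{-k}$. So w.h.p.\ every net point has at most $Cn$ such rows. Moving $x$ by $m^{-3}$ can change signs only in this set $S$ of rows. Since $\tn{b_S}\le\tn{A_S}$, the empirical quantities change by at most $C\tn{A_S}^2/m\prec\gamma$. The maps $\bar F$ and $D$ are Lipschitz on the sphere. The bounds therefore extend to all unit vectors, with $e_0$ in place of $e$.

Let $Q:=A^TA/m$ and $B:=I-Q$, so that $\tn B\le C\sqrt\gamma$. The identity $e=Q^{-1}(B\bar F+e_0)$ transfers these bounds to $e$. For the bound at $x_0$, we use the finite Neumann expansion $Q^{-1}=I+B+B^2Q^{-1}$, as in \cite{WCXY}. It gives
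\[
e(x_0)=e_0(x_0)+B\bar F(x_0)+\Op(\gamma).
\]
The inner products of the first two terms with $\xs$ are centered averages of i.i.d.\ subexponential variables, so they are $\Op(m^{-1/2})$ w.h.p. \qed

\section{Proof of Lemma \ref{lem:cond}}\label{app:cond}
Let $\mathcal F_0$ be generated by $g$ and $\xi_0$. We construct a filtration with two properties. First, $\mathcal F_t$ determines $(\xi_k,z_k,u_k)_{k\le t}$, and hence $H_t$ and the restriction of $P$ to $H_t$. Second, given $\mathcal F_t$, the space $E\cap H_t^\perp$ is a uniformly distributed subspace of $H_t^\perp$. These two spaces have dimensions $n-2-j$ and $m-2-2j$, where $j$ counts the fresh steps before $t$. Both properties hold at $t=0$ by rotation invariance.

If step $t$ is not fresh, then $H_{t+1}=H_t$, and we draw $\xi_{t+1}$ independently of everything else.

If step $t$ is fresh, put $\beta_t:=\nm{Pq_t}^2$. Then
\[
Pq_t=\beta_tq_t+\sqrt{\beta_t(1-\beta_t)}\,\omega_{t+1}
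\]
for a unit vector $\omega_{t+1}$ in $N:=(H_t+\spn(q_t))^\perp$. This identity and $P^2=P$ give the stated forms of $H_{t+1}$ and $P$. Given $\mathcal F_t$, the variable $\beta_t$ has the $\operatorname{Beta}(\frac{n-2-j}2,\frac{m-n-j}2)$ law. By invariance under orthogonal maps of $N$, the vector $\omega_{t+1}$ is uniform on the unit sphere of $N$ and independent of $\beta_t$. Invariance under those maps that also fix $\omega_{t+1}$ gives the second property at time $t+1$.

Draw an independent standard Gaussian vector $\xi'$, and set
\[
\xi_{t+1}:=\nm{P_N\xi'}\,\omega_{t+1}+P_N^\perp\xi' .
\]
Given $\mathcal F_t$, this vector is standard Gaussian. Let $\mathcal F_{t+1}$ be generated by $\mathcal F_t$, $\xi_{t+1}$ and, for a fresh step, $\beta_t$. The first property and \eqref{eq:Ht} follow. The last two estimates in the lemma follow from chi-square tail bounds, $\dim N^\perp\le2T+3$, and a union bound over $t$. \qed

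\section{Proof of Lemma \ref{lem:virt}}\label{app:virt}
We count sign patterns layer by layer, as for threshold networks \cite{BH}. Fix the $m$ sample points and the values of $\sigma_0,\dots,\sigma_{t-1}$ on them. Then $\sigma_t$ is the sign of a linear function of at most $2T+4$ known features. By Sauer's lemma, it takes at most $(m+1)^{2T+4}$ patterns on the sample. All virtual sequences together therefore produce at most $\exp(CT^2L)$ patterns.

At the cost of a factor $2$, replace the Euclidean norm by a maximum over a $1/2$-net of the sphere in $\R^{T+2}$, which has at most $5^{T+2}$ points. By symmetrization and the maximal inequality for finitely many Rademacher sums, the expected supremum is at most
\[
\frac{C\sqrt{T^2L}}m\;\E\Big[\max_i(1+b_i^2)\,\tn{[g,\Xi]}\Big]\le\frac{CTL^{3/2}}{\sqrt m}.
\]
Markov's inequality completes the proof. \qed

\section{Proof of Lemma \ref{lem:coef}}\label{app:coef}
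We may assume $t_1\ge1$, so \eqref{eq:range} holds. By \eqref{eq:Ht} and \eqref{eq:gram}, every step $t<t_1$ is fresh, and the coefficients in \eqref{eq:exp} are unique. The claims are immediate for $t=0$. Fix $1\le t<t_1$.

\subsection{Bounding the coefficients}
By Lemma~\ref{lem:cond}, $P_{H_0}^\perp z_t=\sum_{k=1}^td_kp_k$ with orthonormal $p_k$. Also $P_{H_0}^\perp z_1=dp_1$, where $d:=\sqrt{\beta_0}\nm{P_{H_0}^\perp u_0}$. By \eqref{eq:line}, $d_1=td+\Op(\gamma^{3/4})$ and $d_k\prec\gamma^{3/4}$ for $k\ge2$. Substitute the definition of $p_k$, and note that $d\sqrt{\beta_0}\,q_0=\beta_0P_{H_0}^\perp u_0$. This gives the exact expansion
\[
z_t=P_{H_0}(z_t-t\beta_0u_0)+\sum_{k=1}^td_k\sqrt{1-\beta_{k-1}}\,\xi_k+t\beta_0u_0+\zeta_t ,
\]
with remainder
\[
\zeta_t:=(d_1-td)\sqrt{\beta_0}\,q_0+\sum_{k=2}^td_k\sqrt{\beta_{k-1}}\,q_{k-1}+\sum_{k=1}^td_k\sqrt{1-\beta_{k-1}}\,(\omega_k-\xi_k).
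\]
We have $\zeta_t\in H_t$ and $\zeta_t\prec\gamma^{5/4}$. We apply \eqref{eq:gram} to $\zeta_t$ alone and find that its coefficients are $\Op(\gamma)$. Since $t\beta_0\prec\gamma$, we conclude that $\sum_k|\theta_{tk}|\prec\gamma$.

Thus $z_t=f_tg+\Xi c_t+\Op(\gamma)$. By \eqref{eq:drift}, $z_t=\kappa\xi_0+\Op(\sqrt\gamma)$. Lemma~\ref{lem:std}(d) now gives the bounds on $f_t$ and $\tn{c_t}$, as well as
\begin{equation}\label{eq:xz}
\ip{\xi_k,z_t}=c_{tk}+\Op(\gamma),\qquad k\le T .
\end{equation}

\subsection{Bounding the inverse}
Let $0\le j<t$ and $1\le k\le t$. Consider the virtual sequence with the coefficients in \eqref{eq:exp}. The event $\sigma_j\ne\sgn\ell_j$ requires $|\ell_j|\le|G|\sum_i|\theta_{ji}|$, so its probability is $\Op(\gamma)$. Lemma~\ref{lem:virt}, H\"older's inequality and \eqref{eq:pop} give
\begin{equation}\label{eq:xu}
\ip{\xi_k,u_j}=\E\big[X_k|G|\sgn\ell_j\big]+\Op(\gamma^{7/8})=\rho_jc_{jk}+\Op(\gamma^{7/8}),
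\end{equation}
where $\rho_j\in[0,2]$ does not depend on $k$.

Define the $t\times t$ matrix
\[
\Lambda_{jk}:=\sqrt{\beta_{k-1}(1-\beta_{k-1})}\;\ip{q_{k-1},u_j}.
\]
By Lemma~\ref{lem:cond},
\[
\ip{\omega_k,z_{j+1}}=\ip{P\omega_k,u_j}=\Lambda_{jk}+(1-\beta_{k-1})\ip{\omega_k,u_j}.
\]
Replacing $\omega_k$ by $\xi_k$ and using \eqref{eq:xz} and \eqref{eq:xu}, we obtain
\begin{equation}\label{eq:Lam}
\Lambda_{jk}=c_{j+1,k}-\rho_jc_{jk}+\Op(\gamma^{7/8}).
\end{equation}

For $\theta\in\R^t$, the vector $u:=\sum_{j<t}\theta_ju_j$ lies in $H_t$. Hence $(\sum_k\ip{q_{k-1},u}^2)^{1/2}$ is its distance from $H_0+\spn(\omega_1,\dots,\omega_t)$. By \eqref{eq:gram} and $\omega_k-\xi_k\prec\gamma$, this distance is at least $c\gamma^{1/4}\tn\theta$. The square matrix $\Lambda$ therefore has least singular value at least $c\gamma^{3/4}$.

Let $v=(v_0,v')\in\R\times\R^t$. Since $c_{00}\ge1/2$, we have $|v_0|\le2\tn{\Gamma_tv}$. By \eqref{eq:Lam}, $\tn{\Lambda v'}\prec\tn{\Gamma_tv}+\gamma^{7/8}\tn v$. Hence
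\[
\tn v\prec\gamma^{-3/4}\tn{\Gamma_tv}+\gamma^{1/8}\tn v .
\]
The last term can be absorbed into the left side, which gives the bound on $\Gamma_t^{-1}$. \qed

\section{Proof of Lemma \ref{lem:post}}\label{app:post}
Let $\nm v=1$ and $a:=\tn\mu$. In the scalar model, put $Y:=X+\mu G$ and $R:=G-G^2\mu^TY$. By Bayes' rule,
\[
\E\big[G\,\big|\,|G|,Y\big]=|G|\tanh(|G|\mu^TY).
\]
Since $|\tanh x-x|\le|x|^3$, every function $\sigma$ of $(|G|,Y)$ with $|\sigma|\le1$ satisfies $|\E[R\sigma]|\le Ca^3$.

On the sample, $R$ takes the values $h:=g-b^2\odot(\Xi\mu+a^2g)$. Fix $\lambda\in\R$. By hypothesis, $\sgn z_0,\dots,\sgn z_t,\sgn(v-\lambda)$ are the sample values of a virtual sequence whose terms are functions of $(|G|,Y)$. Lemma~\ref{lem:virt} with $j=0$ and $j=2$ gives
\[
|\ip{h,\sgn(v-\lambda)}|\le C\rho,\qquad \rho:=\eta_0+a^3\le1 .
\]
Let $B:=\rho^{-1/2}$, and let $\bar v$ be $v$ with its entries clipped to $[-B,B]$. Since $\bar v=\frac12\int_{-B}^B\sgn(v-\lambda)\,d\lambda$, we get $|\ip{h,\bar v}|\le C\sqrt\rho$.

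The vector $v-\bar v$ has norm at most $1$ and is supported on a set $S$ with $|S|\le\rho m$. By Lemma~\ref{lem:std}(c)--(e) and $a\le\rho^{1/3}$,
\[
|\ip{h,v-\bar v}|\le\nm{h\odot\mathbf 1_S}\le C\sqrt{L\rho}+CLa\rho^{1/4}\le CL\sqrt\rho .
\]
Thus $|\ip{h,v}|\le C(\eta+La^{3/2})$. The remaining term $a^2b^2\odot g$ has norm at most $Ca^2$. \qed

\section{Proof of Lemma \ref{lem:flip}}\label{app:flip}
The vector $u_t$ maximizes $\ip{u,z_t}$ subject to $|u|=b$. For $t\ge1$, this gives
\[
\ip{z_{t+1},z_t}=\ip{u_t,z_t}\ge\ip{u_{t-1},z_t}=\nm{z_t}^2 .
\]
Hence $\nm{z_{t+1}-z_t}^2\le\nm{z_{t+1}}^2-\nm{z_t}^2$, and
\begin{equation}\label{eq:energy}
\sum_{t\ge1}\nm{z_{t+1}-z_t}^2\le\nm b^2\le2 .
\end{equation}
Also, w.h.p., $\nm{z_t}\ge\nm{z_1}\ge\ip{u_0,z_0}/\nm{z_0}\ge\kappa-o(1)$. This gives $\tn{x_t}\ge1/4$.

A standard Gaussian vector in $\R^k$ has norm at most $x\sqrt k$ with probability at most $(Cx)^k$. We use this twice, with $\rho:=\gamma^{C_2}$ for a large constant $C_2$. Recall that $\gamma\le1/2$.

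First, condition on $g$. At most $(e/\gamma)^{2n}$ vectors $\Delta$ have entries in $\{0,\pm2b_i\}$ and at most $2n$ nonzero entries. For each nonzero one, the part of $A^T\Delta/\tn\Delta$ orthogonal to $\xs$ is standard Gaussian in dimension $n-1$. Outside an event of probability $(e/\gamma)^{2n}(C\rho)^{n-1}\le e^{-n}$, all of them satisfy $\tn{A^T\Delta}\ge\rho\sqrt n\tn\Delta$. Then $\nm{P\Delta}\ge\frac12\rho\sqrt\gamma\,\nm\Delta$.

Second, take a union bound over sets $S$ with $|S|=2n$ and over a $\rho$-net of the unit sphere. Outside an event of probability
\[
(e/\gamma)^{2n}(3/\rho)^n(C\rho/\sqrt\gamma)^{2n}\le e^{-n},
\]
all net points satisfy $\tn{A_Sx}\ge3\rho\sqrt m$. By Lemma~\ref{lem:std}(a), $\tn{A_Sx}\ge\rho\sqrt m\tn x$ for all $x$ and all $S$ with $|S|\ge2n$.

Now let $S$ be the support of $\Delta_t$. If $|S|\le2n$, the first bound gives $\nm{\Delta_t}\le\gamma^{-C}\nm{z_{t+1}-z_t}$. If $|S|>2n$, we use that $|z_{t,i}|\le|z_{t,i}-z_{t-1,i}|$ on $S$. The second bound then gives $\nm{z_t-z_{t-1}}\ge\rho/4$. Since $\nm{\Delta_t}\le4$ for every $t$, in this case $\nm{\Delta_t}\le\gamma^{-C}\nm{z_t-z_{t-1}}$. Summing over $t\ge2$ and using \eqref{eq:energy} proves the lemma. \qed

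\section{Proof of Lemma \ref{lem:loc}}\label{app:loc}
Let $d:=\tn{x-\xs}\in(0,\delta_0]$, and let $S$ be the set where $\sgn(Ax)\ne\sgn g$. On $S$ we have $b_i\le|a_i^T(x-\xs)|$. Since $u(x)-g=-2g\odot\mathbf 1_S$,
\[
\tn{F(x)-\xs}\le Cm^{-1}\tn{A_S}^2\,d .
\]
By Lemma~\ref{lem:std}(a) and (c), $|S|\le C(mr+L)+4md^2/r^2$ for every $r>0$. Take $r=d^{2/3}$, and use Lemma~\ref{lem:std}(b) with $p\log(e/p)\le Cp^{3/4}$. This gives
\[
\tn{F(x)-\xs}\le Cd\,(d+\gamma)^{1/2}.
\]
For small $\delta_0$, the right side is at most $d^{5/4}$ when $\gamma\le d\le\delta_0$, and at most $\gamma^{1/4}d$ when $d\le\gamma$. The error therefore falls below $m^{-3}$ within $C(\log L+L/\log(1/\gamma))$ steps. At that point $|a_i^T(x-\xs)|<m^{-2}\le b_i$ for all $i$. So $S$ is empty, and the next iterate is $\xs$. \qed

\end{document}
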